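\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Hc}{\mathcal H_\omega}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Jc}{\mathcal J}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\AM}{AM}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\Toep}{Toep}
\DeclareMathOperator{\tr}{tr}

\title{Quantization of the extended K-energy and the convergence of Donaldson's iteration to the weak Calabi flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

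\begin{document}
\maketitle

\begin{abstract}
Let $(X,L)$ be a polarized manifold and let $T_k=\Hilb_k\circ\FS_k$ be Donaldson's map on the space of Hermitian forms on $H^0(X,kL)$. It is expected that $2k^2t$ iterations of $T_k$ approximate the Calabi flow at time $t$. We prove this for all $t\geq0$: the iterates $d_1$-converge to the weak Calabi flow, whether or not the smooth flow has become singular. The same holds for the balancing flow, whose convergence was established by Fine up to the first singular time. The proof has two parts. First, the quantized K-energies converge to the extended K-energy on $\Ec^2$, together with their resolvents. Second, $T_k$ satisfies an evolution variational inequality with a summable error. As an application, using a recent theorem of Hisamoto, we show that on a K-unstable manifold Kempf's optimal destabilizers of the Chow points converge to the optimal destabilizing geodesic ray.
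\end{abstract}

\section{Introduction}

Let $X$ be a connected projective manifold of dimension $n$, and $(L,h)$ a Hermitian line bundle whose curvature form $\omega\in c_1(L)$ is K\"ahler. We normalize $dd^c$ so that $he^{-u}$ has curvature $\omega_u=\omega+dd^cu$, and put
$$\Hc=\{u\in C^\infty(X):\ \omega_u>0\},\qquad \MA(u)=V^{-1}\omega_u^n,\qquad V=\int_X\omega^n.$$
Let $S_u=\tr_{\omega_u}\Ric\omega_u$ be the scalar curvature and $\bar S$ its mean. For the Mabuchi metric $\|f\|_u^2=\int_Xf^2\MA(u)$, the K-energy $\Kc$ has gradient $\bar S-S_u$. Its downward gradient flow is the Calabi flow $\dot c_t=S_{c_t}-\bar S$.

Donaldson \cite{Do1,Do2} developed a finite dimensional model of this picture. For $k$ so large that $kL$ is very ample, let $\Bc_k$ be the space of positive Hermitian forms on $H^0(X,kL)$, and let $N=N_k=\dim H^0(X,kL)$. The spaces $\Hc$ and $\Bc_k$ are related by the maps
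$$\Hilb_k(u)(s,s)=\int_X|s|^2_{h^k}e^{-ku}\MA(u),\qquad \FS_k(H)=\frac1k\log\Big(\frac1N\sum_i|s_i|^2_{h^k}\Big),$$
where $(s_i)$ is an $H$-orthonormal basis. The fixed points of $T_k=\Hilb_k\circ\FS_k$ are the balanced metrics, and iterating $T_k$ is the standard way of computing them \cite{Do4}. For a fixed $u\in\Hc$ the expansion of the Bergman kernel gives
$$\FS_k(\Hilb_k(u))=u+\frac{S_u-\bar S}{2k^2}+O(k^{-3}).$$
One step of the iteration thus resembles a step of length $1/2k^2$ along the Calabi flow. This leads to the following expectation, which goes back to Donaldson (see \cite{Do4} and the discussions in \cite{Fi,Be}).

\begin{conjecture}\label{conj}
For $c_0\in\Hc$, the potentials $\FS_k\big(T_k^{\lfloor2k^2t\rfloor}\Hilb_k(c_0)\big)$ converge as $k\to\infty$ to the Calabi flow starting at $c_0$, evaluated at time $t$.
\end{conjecture}

The expansion does not prove this. It would have to be applied about $k^2$ times in succession, to potentials over which one has no control. Berman \cite{Be} proved the analogous statement for variants of $T_k$ that quantize K\"ahler--Ricci flows, where a maximum principle is available. For the Calabi flow the closest result is due to Fine \cite{Fi}. He replaced the iteration by the \emph{balancing flow}, which in our normalization of time reads
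\begin{equation}\label{bal}
\dot H=2k^2\big(T_k(H)-H\big),
\end{equation}
and showed that it converges smoothly to the Calabi flow for as long as the latter exists. To our knowledge, convergence of the iteration itself has not been proved on any time interval.

There is a second question. The iteration and the balancing flow are defined for all time, while the smooth Calabi flow can blow up in finite time, even on $\mathbb P^{10}$ \cite{OA}. What do the finite dimensional dynamics converge to after the singularity, if they converge at all?

\paragraph{The large $k$ limit of the iteration and of the balancing flow.}
We answer both questions in the framework of Berman--Darvas--Lu \cite{BDL}. They showed that $\Kc$ extends to a convex lower semicontinuous functional on the CAT(0) space $(\Ec^2,d_2)$ of finite energy potentials, and that the extension can be approximated from $\Hc$. Its gradient flow is the \emph{weak Calabi flow}, first constructed by Streets \cite{St}. It exists for all time and equals the smooth flow up to the first singularity.

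\begin{theorem}[Theorem \ref{main}]\label{A}
Let $c_0\in\Hc$ and let $t\mapsto c_t$ be the weak Calabi flow starting at $c_0$. Let $x_k(t)\in\Bc_k$ be either $T_k^{\lfloor2k^2t\rfloor}\Hilb_k(c_0)$, or the solution of \eqref{bal} starting at $\Hilb_k(c_0)$. Then for every $t_*<\infty$,
$$\lim_{k\to\infty}\ \sup_{0\leq t\leq t_*}d_1\big(\FS_k(x_k(t)),c_t\big)=0.$$
\end{theorem}

$\bullet$ This proves Conjecture \ref{conj} in the strong topology of pluripotential theory. In particular the Fubini--Study forms converge as currents and their volume forms converge weakly. Before the first singular time, this topology is weaker than the one Fine obtains for \eqref{bal}.

$\bullet$ Nothing is assumed about automorphisms, stability or the existence of a csc-K metric. Theorem \ref{main} also allows singular initial potentials and gives convergence of the energies.

$\bullet$ The continuation of the Calabi flow through its singularities, originally defined by metric geometry, is therefore the one selected by projective embeddings.

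\paragraph{Convergence of the quantized K-energy.}
The space $\Bc_k$ carries distances $d_{p,k}$ modelled on $d_p$. It also carries Donaldson's convex functional $\Kc_k$, whose gradient flow is \eqref{bal}. These are recalled in Section \ref{quant}. For $H_k\in\Bc_k$ and $u\in\Ec^2$ we write $H_k\to u$ if
\begin{equation}\label{conv}
d_{2,k}(H_k,\Hilb_k(v))\to d_2(u,v)\quad\text{for all }v\in\Hc.
\end{equation}
It is classical that $\Kc_k(\Hilb_k(v))\to\Kc(v)$ for a fixed $v\in\Hc$. To pass to the limit in a flow one needs lower bounds along arbitrary sequences. Let $R_\tau(w)$ denote the minimizer of $\Kc+d_2(\cdot,w)^2/2\tau$, and $R_{k,\tau}$ its analogue on $\Bc_k$.

\begin{theorem}[Theorem \ref{gamma}]\label{B}
If $H_k\to u$, then $\liminf_k\Kc_k(H_k)\geq\Kc(u)$ and $R_{k,\tau}(H_k)\to R_\tau(u)$ for all $\tau>0$. For every $u\in\Ec^2$ there is a sequence $U_k\to u$ with $\Kc_k(U_k)\to\Kc(u)$.
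\end{theorem}

Thus the extension of \cite{BDL} is exactly the variational limit of the functionals $\Kc_k$.

\paragraph{Optimal destabilizers.}
Suppose that $\Kc$ has negative slope along some geodesic ray in $\Ec^2$. By Xia \cite{Xi} there is then a unique unit speed ray $\gamma$ from $0$ of most negative slope. At level $k$ the same role is played by the ray $\gamma^k$ in $\Bc_k$ given by Kempf's optimal one-parameter subgroup \cite{Ke} for the Chow point of $X$. Yao \cite{Ya} asked whether the former is quantized by the latter, and proposed a route under additional assumptions.

\begin{theorem}[Theorem \ref{kempf}]\label{C}
In this situation let $k\to\infty$ along a sequence such that every positive integer divides all but finitely many of its terms. Then $d_1(\FS_k(\gamma_s^k),\gamma_s)\to0$ for every $s\geq0$, and the optimal slopes converge.
\end{theorem}

This statement uses Hisamoto's recent proof \cite{Hi} of Donaldson's conjecture on the infimum of the Calabi functional. The proofs of Theorems \ref{A} and \ref{B} do not rely on results of \cite{Hi}.

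\paragraph{The method and its sources.}
We never estimate the geometry of the iterates, and the Bergman kernel is only expanded at fixed smooth potentials. As in Donaldson's paper \cite{Do3}, convexity bounds $\Kc_k$ from below by its tangent function at $\Hilb_k(v)$. We show that these bounds, for varying $v$, recover the minimum of $\Kc+d_2(\cdot,w)^2/2\tau$. This requires smooth approximate solutions of the corresponding Euler--Lagrange equation. Such solutions were constructed by degree theory in \cite{Hi}, using a system coupled with $\varepsilon$-subgeodesics. Section \ref{secdual} follows the same strategy with a different construction: we truncate the geodesic velocity and apply the estimates of Chen--Cheng \cite{CC}.

The passage from resolvents to gradient flows is a familiar principle \cite{AGS,Ba,KS}. It does not cover $T_k$, which is an explicit scheme on a space whose curvature grows with $k$. The main observation here is Proposition \ref{step}. The map $T_k$ is an Euler step for the \emph{linear} structure of $\Bc_k$, and for that structure the squared distance becomes concave after adding a multiple of $\log\det$.

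\paragraph{Organization of the paper.}
Section \ref{secprel} collects background material. Section \ref{secdual} proves the dual bound for the Moreau envelope of $\Kc$, and Section \ref{secgamma} deduces Theorem \ref{B}. Section \ref{seciter} contains the variational inequality for $T_k$. Theorems \ref{A} and \ref{C} are proved in Section \ref{secmain}.

\section{Preliminaries}\label{secprel}

\subsection{The finite energy spaces and the extended K-energy}

The Aubin--Mabuchi energy $\AM$ is the primitive of $\MA$ with $\AM(0)=0$. For a smooth closed real $(1,1)$-form $\alpha$, put $\bar\alpha=nV^{-1}\int_X\alpha\wedge\omega^{n-1}$. Let $\Jc_\alpha$ be the functional with gradient $\tr_{\omega_u}\alpha-\bar\alpha$ and $\Jc_\alpha(0)=0$. Then $\Jc_\omega\geq0$, and the Chen--Tian formula reads
$$\Kc=\Ent-\Jc_{\Ric\omega},\qquad \Ent(u)=\int_X\log\frac{\omega_u^n}{\omega^n}\,\MA(u)\geq0.$$

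By Darvas \cite{Da1,Da2}, the completion of $\Hc$ for the $L^p$ path length metric $d_p$ is the finite energy space $\Ec^p$, and $(\Ec^2,d_2)$ is CAT(0). One has $d_1\leq d_2$ and
\begin{equation}\label{d1}
d_1(u,v)=\AM(u)+\AM(v)-2\AM(P(u,v)),
\end{equation}
where $P(u,v)$ is the largest $\omega$-psh function below $u$ and $v$. A $d_p$-bounded decreasing sequence $d_p$-converges to its pointwise limit, which lies in $\Ec^p$. We also use the standard bounds
\begin{equation}\label{C0}
|\sup_Xu|+|\Jc_{\Ric\omega}(u)|\leq C_0\big(1+d_1(u,0)\big).
\end{equation}

\begin{theorem}[{\cite[Theorem 4.7, Corollary 4.8]{BDL}}]\label{bdl}
The Chen--Tian formula defines a $d_1$-lsc functional $\Kc:\Ec^1\to(-\infty,\infty]$, convex along finite energy geodesics. Moreover:
\begin{itemize}
\item[(i)] for $u\in\Ec^2$ there are $v_j\in\Hc$ with $d_2(v_j,u)\to0$ and $\Kc(v_j)\to\Kc(u)$;
\item[(ii)] a $d_1$-bounded sequence on which $\Kc$ is bounded above has a $d_1$-convergent subsequence.
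\end{itemize}
\end{theorem}

Part (ii) rests on the compactness theorem of \cite{BBEGZ}.

Let $\mathcal U=\{v\in C^2(X):\omega_v>0\}$, with the $C^2$ topology. For $v,w\in\mathcal U$ let $(u_s)_{0\leq s\leq1}$ be the weak geodesic from $v$ to $w$. It is convex in $s$, with initial velocity
$$\xi(v,w)=\inf_{0<s\leq1}\frac{u_s-v}{s}.$$
We have $|\xi(v,w)|\leq\sup|v-w|$ and $\xi(v+c,w)=\xi(v,w)-c$ for constants $c$. By \cite[Lemma 4.11]{Da2},
\begin{equation}\label{vel}
d_p(v,w)^p=\int_X|\xi(v,w)|^p\MA(v),\qquad \AM(w)-\AM(v)=\int_X\xi(v,w)\MA(v).
\end{equation}
The second formula follows from the first with $p=1$, after subtracting a large constant from $v$. For $v,w\in\Hc$ and $\alpha\geq0$ one has the slope inequality (\cite[Lemma 3.5]{BB}; see also the proof of \cite[Proposition 6.1]{BDL}):
\begin{equation}\label{slope}
(\Kc+\Jc_\alpha)(w)-(\Kc+\Jc_\alpha)(v)\geq\int_X\big(\bar S-S_v+\tr_{\omega_v}\alpha-\bar\alpha\big)\,\xi(v,w)\MA(v).
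\end{equation}

\subsection{The estimates of Chen--Cheng}

We write $\Delta_vf=\tr_{\omega_v}dd^cf$.

\begin{theorem}[\cite{CC}]\label{cc}
Suppose that $v\in\Hc$, $\omega_v^n=e^F\omega^n$ and $\Delta_vF=\tr_{\omega_v}\eta+f$, where $f$ is a smooth function and $\eta$ is a smooth closed real $(1,1)$-form. Then for every $p<\infty$,
$$\|v-\sup_Xv\|_{W^{4,p}}\leq C,\qquad C^{-1}\omega\leq\omega_v\leq C\omega.$$
Here $C$ depends only on $(X,\omega)$, $p$, bounds for $\eta$, and upper bounds for $\sup|f|$ and $\Ent(v)$.
\end{theorem}

\subsection{Gradient flows in CAT(0) spaces}

We refer to \cite{Ma,AGS,Ba} for the following facts. Let $G\not\equiv+\infty$ be convex and lsc on a complete CAT(0) space $(M,d)$. For $\tau>0$ the \emph{Moreau envelope}
$$G^\tau(w)=\min_{y\in M}\Big(G(y)+\frac{d(y,w)^2}{2\tau}\Big)$$
is continuous in $w$ and increases to $G$ as $\tau\downarrow0$. The minimum is attained at a unique point $R_\tau(w)$. The map $R_\tau$ is $1$-Lipschitz, and
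\begin{equation}\label{strong}
G(y)+\frac{d(y,w)^2}{2\tau}\geq G^\tau(w)+\frac{d(y,R_\tau(w))^2}{2\tau}\qquad\text{for all }y\in M.
\end{equation}
If $G(c_0)<\infty$, the gradient flow is the continuous curve $c_t=\lim_{m\to\infty}R_{t/m}^m(c_0)$. The function $G(c_t)$ is finite and continuous for $t>0$, with derivative $-|\partial G|(c_t)^2$ almost everywhere, where
$$|\partial G|(u)=\sup_{y\neq u}\frac{(G(u)-G(y))_+}{d(u,y)}.$$
For $G=\Kc$ on $\Ec^2$ this is the weak Calabi flow.

\subsection{The quantized K-energy}\label{quant}

We identify tangent vectors at $H\in\Bc_k$ with $H$-selfadjoint operators $A$, by means of the geodesics $H_s=H(e^{-ksA}\cdot,\cdot)$. We write $A=\log_HH_1$ and set
$$\langle A,B\rangle=\tfrac1N\tr AB,\qquad\|A\|_p^p=\tfrac1N\tr|A|^p,\qquad d_{p,k}(H,H')=\|\log_HH'\|_p.$$
Each $d_{p,k}$ is a metric, and $d_{1,k}\leq d_{2,k}$. The space $(\Bc_k,d_{2,k})$ is a Hadamard manifold, so
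\begin{equation}\label{emi}
d_{2,k}(H',H'')\geq\|\log_HH'-\log_HH''\|_2.
\end{equation}
With $O_k=\Hilb_k(0)$, define
$$\AM_k(H)=-\frac1{kN}\log\det(H/O_k),\qquad \Kc_k(H)=2k\big(\AM(\FS_k(H))-\AM_k(H)\big).$$
Up to normalization, $\Kc_k$ is the logarithm of the Chow norm \cite{Zh,Do2}. It is geodesically convex, because $s\mapsto\FS_k(H_s)$ is a subgeodesic and $\AM_k(H_s)$ is affine.

Let $(s_i)$ be an $H$-orthonormal eigenbasis of $A$, with eigenvalues $a_i$. The derivative of $\FS_k(H_s)$ at $s=0$ is
$$\sigma(A)=\frac{\sum_ia_i|s_i|^2}{\sum_i|s_i|^2}.$$
Define the operator $\mu(H)$ by $T_k(H)=H(\mu(H)\cdot,\cdot)$. Then $\int_X\sigma(A)\MA(\FS_k(H))=\langle A,\mu(H)\rangle$, and hence
\begin{equation}\label{grad}
\tr\mu(H)=N,\qquad\nabla\Kc_k(H)=2k\big(\mu(H)-1\big).
\end{equation}
So \eqref{bal} is the gradient flow of the smooth convex function $\Kc_k$, and it exists for all time.

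For $v\in\Hc$ define $B_k(v)$ by $\FS_k(\Hilb_k(v))=v+k^{-1}\log B_k(v)$. Then $\int_XB_k(v)\MA(v)=1$. The expansion of the Bergman kernel \cite{Lu,MM} gives
\begin{equation}\label{berg}
B_k(v)=1+\frac{S_v-\bar S}{2k}+O(k^{-2})
\end{equation}
in $C^\infty$, uniformly for $v$ in compact subsets of $\Hc$. By \cite{CS,Bn,DLR},
\begin{equation}\label{dist}
d_{2,k}(\Hilb_k(v),\Hilb_k(w))\to d_2(v,w)\qquad(v,w\in\Hc).
\end{equation}
Consequently $H_k\to u$ holds if and only if $\limsup_kd_{2,k}(H_k,\Hilb_k(v_j))\to0$ for some sequence $v_j\in\Hc$ that $d_2$-converges to $u$. Also, $H_k\to u$ and $H_k'\to u'$ imply $d_{2,k}(H_k,H'_k)\to d_2(u,u')$.

Parts (i) and (ii) of the next lemma are due to Donaldson \cite{Do2,Do3}. Part (iii) is in the spirit of \cite{Bn}; see \cite{Fs} for finer statements.

\begin{lemma}\label{asym}
Let $v,w\in\Hc$, $G_k=\nabla\Kc_k(\Hilb_k(v))$ and $A_k=\log_{\Hilb_k(v)}\Hilb_k(w)$. Then:
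\begin{itemize}
\item[(i)] $\Kc_k(\Hilb_k(v))\to\Kc(v)$ and $\AM_k(\Hilb_k(v))\to\AM(v)$;
\item[(ii)] $G_k$ is bounded in operator norm, and $\limsup_k\|G_k\|_2^2\leq\int_X(S_v-\bar S)^2\MA(v)$;
\item[(iii)] $\langle G_k,A_k\rangle\to\int_X(\bar S-S_v)\,\xi(v,w)\MA(v)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The function $\ell_k=2k(\AM-\AM_k\circ\Hilb_k)$ vanishes at $0$. Its derivative at $u$ in the direction $f$ is
$$2\int_Xf\big(k(1-B_k(u))+\Delta_uB_k(u)\big)\MA(u).$$
Integrating along the segment from $0$ to $v$ and using \eqref{berg}, we get $\ell_k(v)\to\Kc(v)$. Since $\FS_k(\Hilb_k(v))=v+O(k^{-2})$, we also have $\Kc_k(\Hilb_k(v))=\ell_k(v)+O(k^{-1})$.

(ii) Let $\Toep(f)$ be multiplication by $f$ followed by orthogonal projection onto holomorphic sections, for the $L^2$ product defining $\Hilb_k(v)$. Its operator norm is at most $\sup|f|$, and
\begin{equation}\label{toep}
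\|\Toep(f)\|_2^2\leq\int_Xf^2B_k(v)\MA(v),\qquad\langle\Toep(f),A\rangle=\int_Xf\sigma(A)B_k(v)\MA(v).
\end{equation}
Put $v'=\FS_k(\Hilb_k(v))$. Then $\mu(\Hilb_k(v))=\Toep\big(B_k(v)^{-1}\omega_{v'}^n/\omega_v^n\big)$. By \eqref{grad} and \eqref{berg}, $G_k=\Toep(f_k)$ with $f_k\to\bar S-S_v$ uniformly. This proves (ii).

(iii) By \eqref{toep} it suffices to show that $\sigma(A_k)\to\xi:=\xi(v,w)$ in $L^1$. The eigenvalues of $A_k$ are uniformly bounded, and so are the functions $\sigma(A_k)$. Let $H_s$ be the geodesic from $\Hilb_k(v)$ to $\Hilb_k(w)$, and $u_s$ the weak geodesic from $v$ to $w$. The comparison principle gives $\FS_k(H_s)\leq u_s+O(k^{-2})$. By convexity in $s$,
$$\sigma(A_k)\leq\frac{u_s-v+O(k^{-2})}{s}\qquad(0<s\leq1).$$
Thus $\limsup_k\sigma(A_k)\leq\xi$ pointwise, and $(\sigma(A_k)-\xi)_+\to0$ in $L^1$. On the other hand, by (i) and \eqref{vel},
$$\int_X\sigma(A_k)B_k(v)\MA(v)=\tfrac1N\tr A_k=\AM_k(\Hilb_k(w))-\AM_k(\Hilb_k(v))\to\int_X\xi\,\MA(v).$$
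So the negative part of $\sigma(A_k)-\xi$ also tends to $0$ in $L^1$.
\end{proof}

Convexity and Lemma \ref{asym} with $v=0$ give a constant $C_1\geq1$, independent of $k$, such that
\begin{equation}\label{lower}
\Kc_k(H)\geq-C_1\big(1+d_{1,k}(H,O_k)\big)\qquad\text{for all }H\in\Bc_k.
\end{equation}

\section{A dual bound for the Moreau envelope of the K-energy}\label{secdual}

For $v,w\in\Hc$ and $\tau>0$ put
$$\mathcal D_\tau(v,w)=\Kc(v)+\int_X(\bar S-S_v)\,\xi(v,w)\MA(v)-\frac\tau2\int_X(S_v-\bar S)^2\MA(v).$$
This section is devoted to the following result.

\begin{theorem}\label{dual}
For $w\in\Hc$ and $\tau>0$ we have $\sup_{v\in\Hc}\mathcal D_\tau(v,w)\geq\Kc^\tau(w)$.
\end{theorem}

Taking $\omega_w$ as the background form changes both sides by the same constant. So in this section we assume $w=0$, and we write $\xi_v=\xi(v,0)$.

\subsection{Truncating the distance}

For $\rho>0$ let $\theta_\rho(y)=\max(-\rho,\min(y,\rho))$ and
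$$\chi_\rho(y)=y\,\theta_\rho(y)-\tfrac12\theta_\rho(y)^2=\int_0^\rho(|y|-c)_+\,dc.$$
For $u\in\Ec^1$ and $c\geq0$ define
$$q^+(u,c)=\tfrac12\big(d_1(u+c,0)-\AM(u)-c\big),\qquad q^-(u,c)=\tfrac12\big(d_1(u-c,0)+\AM(u)-c\big),$$
and set $Q_\rho(u)=\int_0^\rho\big(q^+(u,c)+q^-(u,c)\big)\,dc$. The functions $q^\pm(\cdot,c)$ are $1$-Lipschitz for $d_1$. For $v\in\Hc$, formula \eqref{vel} gives $q^\pm(v,c)=\int_X(\pm\xi_v-c)_+\MA(v)$. Hence $q^\pm\geq0$ on $\Ec^1$, and for $v\in\Hc$
\begin{equation}\label{Q}
Q_\rho(v)=\int_X\chi_\rho(\xi_v)\MA(v)\geq\rho\,d_1(v,0)-\frac{\rho^2}2,\qquad Q_\infty(v)=\frac12d_2(v,0)^2.
\end{equation}

\begin{lemma}\label{trunc}
The numbers $I_\rho=\inf_{\Hc}(\Kc+Q_\rho/\tau)$ satisfy $\lim_{\rho\to\infty}I_\rho\geq\Kc^\tau(0)$.
\end{lemma}

\begin{proof}
We first claim that if $u\in\Ec^1$ and $Q_\infty(u)<\infty$, then $u\in\Ec^2$ and $\frac12d_2(u,0)^2\leq Q_\infty(u)$. Let $u_j\in\Hc$ decrease to $u$. By \eqref{d1} we have $q^+(u,c)=-\AM(P(u+c,0))$, so $q^+(u_j,c)\leq q^+(u,c)$. Also $q^-(u_j,c)=0$ for $c\geq\sup_Xu_1$, and $q^-(u_j,c)\to q^-(u,c)$ uniformly in $c$. Therefore
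$$\limsup_j\tfrac12d_2(u_j,0)^2=\limsup_jQ_\infty(u_j)\leq Q_\infty(u).$$
The sequence $u_j$ is decreasing and $d_2$-bounded, so the claim follows.

The function $I_\rho$ is nondecreasing and $I_\rho\leq0$. Let $\rho_0=\tau(C_0+1)$. By \eqref{C0} and \eqref{Q}, for $\rho\geq\rho_0$ and $v\in\Hc$,
$$\Kc(v)+Q_\rho(v)/\tau\geq d_1(v,0)-C_0-\rho_0^2/2\tau.$$
For integers $j\geq\rho_0$ choose $v_j\in\Hc$ with $\Kc(v_j)+Q_j(v_j)/\tau\leq I_j+1/j$. This sequence is $d_1$-bounded and $\Kc(v_j)\leq1$. By Theorem \ref{bdl} a subsequence $d_1$-converges to some $u\in\Ec^1$. Since $\Kc$ is lsc and $Q_\rho$ is continuous, we get $\lim_jI_j\geq\Kc(u)+Q_\rho(u)/\tau$ for every finite $\rho$. Now let $\rho\to\infty$ and apply the claim.
\end{proof}

\subsection{Approximate critical points}

\begin{lemma}\label{cont}
The map $v\mapsto\xi_v$ is continuous from $\mathcal U$ to $L^1(X,\omega^n)$.
\end{lemma}

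\begin{proof}
Let $v_j\to v$ in $\mathcal U$. By the comparison principle, the geodesics from $v_j$ to $0$ converge uniformly to the geodesic from $v$ to $0$. Since $\xi$ is an infimum of difference quotients, $\limsup_j\xi_{v_j}\leq\xi_v$ pointwise. The functions $\xi_{v_j}$ are uniformly bounded, and the densities of $\MA(v_j)$ converge uniformly to a positive function. So \eqref{vel} gives $\int_X(\xi_{v_j}-\xi_v)\MA(v)\to0$. Together these facts imply $L^1$ convergence.
\end{proof}

Fix $b>0$ such that $\alpha=b\omega+\Ric\omega$ is K\"ahler. Fix also $\rho\geq\tau(C_0+1)$ and write $\theta=\theta_\rho$. When $v$ is understood, we put $\bar g=\int_Xg\,\MA(v)$.

\begin{lemma}\label{apriori}
There is $C_2\geq1$ with the following property. Suppose that $t\in[0,1]$, $v\in\Hc$ and $g\in C^\infty(X)$ satisfy $|g|\leq\rho/\tau$ and
\begin{gather}
\bar S-S_v+(1-t)(\tr_{\omega_v}\alpha-\bar\alpha)=t(g-\bar g),\qquad(1-t)\AM(v)=t\bar g,\label{path}\\
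\int_Xg\,\xi_v\MA(v)\geq\frac1\tau\int_X\theta(\xi_v)\,\xi_v\MA(v)-1.\label{tol}
\end{gather}
Then $\|v\|_{C^3}\leq C_2$ and $\omega_v\geq\omega/C_2$.
\end{lemma}

\begin{proof}
Apply \eqref{slope} with $w=0$ and the form $(1-t)\alpha$. By \eqref{path} and \eqref{vel},
$$-\Kc(v)-(1-t)\Jc_\alpha(v)\geq t\int_X(g-\bar g)\xi_v\MA(v)=t\int_Xg\,\xi_v\MA(v)+(1-t)\AM(v)^2.$$
We have $\Kc+(1-t)\Jc_\alpha=\Ent-t\Jc_{\Ric\omega}+(1-t)b\Jc_\omega$, with $\Jc_\omega\geq0$. Moreover $y\,\theta(y)\geq\rho|y|-\rho^2/4$. Using \eqref{tol}, \eqref{C0} and $\rho/\tau\geq C_0+1$, we obtain
$$\Ent(v)+t\,d_1(v,0)+(1-t)\AM(v)^2\leq C_0+1+\rho^2/4\tau.$$
Since $|\AM(v)|\leq d_1(v,0)$, this bounds both $\Ent(v)$ and $|\AM(v)|$.

With $F=\log(\omega_v^n/\omega^n)$, the first equation in \eqref{path} is equivalent to
\begin{equation}\label{Feq}
\Delta_vF=\tr_{\omega_v}(t\alpha-b\omega)+nb-t\bar\alpha+t(g-\bar g).
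\end{equation}
Theorem \ref{cc} with $p>2n$ bounds $v-\sup_Xv$ in $C^3$ and bounds $\omega_v$ from below. The bound on $\AM(v)$ then controls $\sup_Xv$.
\end{proof}

\begin{proposition}\label{LS}
For every $\delta\in(0,1)$ there is $v\in\Hc$ with $\mathcal D_\tau(v,0)\geq\Kc(v)+Q_\rho(v)/\tau-\delta$.
\end{proposition}

\begin{proof}
The set $\mathcal C=\{v\in C^3(X):\|v\|_{C^3}\leq2C_2,\ \omega_v\geq\omega/2C_2\}$ is relatively compact in $\mathcal U$. By Lemma \ref{cont}, the functions $\theta(\xi_v)$ with $v\in\mathcal C$ form a relatively compact subset of $L^1$. Let $P_\varepsilon$ be the heat semigroup of $(X,\omega)$ and put
$$g_v=\tau^{-1}P_\varepsilon\big(\theta(\xi_v)\big).$$
Then $|g_v|\leq\rho/\tau$. For $\varepsilon>0$ fixed and small enough,
\begin{equation}\label{close}
\big(\sup|\xi_v|+\rho\big)\int_X\big|g_v-\tau^{-1}\theta(\xi_v)\big|\MA(v)\leq\delta\qquad\text{for all }v\in\mathcal C.
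\end{equation}
In particular \eqref{tol} holds with $g=g_v$. The map $v\mapsto g_v$ is continuous and bounded with values in each $C^m(X)$.

Fix $\beta\in(0,1)$. For $t\in[0,1]$ and $v\in\mathcal C\cap C^{4,\beta}$, define $\Psi_t(v)$ in three steps.
\begin{enumerate}
\item Solve $\Delta_vf=t(\tr_{\omega_v}\alpha-\bar\alpha+g_v-\bar g_v)$ with $\int_Xf\omega^n=0$. This is possible because the right side has mean zero for $\MA(v)$.
\item Solve $\omega_\psi^n=e^{f+b\psi}\omega^n$ with $\omega_\psi>0$, by the Aubin--Yau theorem.
\item Let $\Psi_t(v)$ be the translate of $\psi$ with $\AM(\Psi_t(v))=t(\AM(v)+\bar g_v)$.
\end{enumerate}
Suppose $v$ stays in a bounded subset of $C^{4,\beta}$. Then $f$ is bounded in $C^{4,\beta}$ by Schauder theory, and $\psi$ is bounded in $C^{6,\beta}$ by the Aubin--Yau estimates. Both equations have unique solutions. So $(t,v)\mapsto\Psi_t(v)$ is continuous and compact on such sets, as a map into $C^{4,\beta}$. Clearly $\Psi_0\equiv0$.

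Let $v$ be a fixed point of $\Psi_t$. Then $\log(\omega_v^n/\omega^n)-f-bv$ is constant, so $v$ is smooth by bootstrapping. It satisfies \eqref{Feq}, and hence \eqref{path}, with $g=g_v$. Lemma \ref{apriori} gives $\|v\|_{C^3}\leq C_2$ and $\omega_v\geq\omega/C_2$. Schauder estimates then bound $f$ in $C^{2,\beta}$. Applied to the differentiated Monge--Amp\`ere equation, they give $\|v\|_{C^{4,\beta}}\leq C_3$, with $C_3>0$ independent of $t$ and $v$.

Consequently no $\Psi_t$ has a fixed point on the boundary of the bounded open set
$$\big\{v\in C^{4,\beta}:\ \|v\|_{C^3}<2C_2,\ \omega_v>\omega/2C_2,\ \|v\|_{C^{4,\beta}}<2C_3\big\},$$
which contains $0$. By Leray--Schauder degree theory, $\Psi_1$ has a fixed point $v$ in this set.

For $t=1$, \eqref{path} says that $\bar g_v=0$ and $\bar S-S_v=g_v$. Therefore
$$\mathcal D_\tau(v,0)=\Kc(v)+\int_X\Big(g_v\xi_v-\frac\tau2g_v^2\Big)\MA(v).$$
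By \eqref{close}, replacing $g_v$ with $\theta(\xi_v)/\tau$ changes the integral by at most $\delta$. After this replacement the integral equals $Q_\rho(v)/\tau$, by \eqref{Q}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dual}]
Proposition \ref{LS} gives $\sup_v\mathcal D_\tau(v,0)\geq I_\rho$ for all large $\rho$. Now apply Lemma \ref{trunc}.
\end{proof}

\section{Convergence of the quantized K-energy}\label{secgamma}

We first check that an energy bound allows us to pass from Hermitian forms to their Fubini--Study potentials.

\begin{lemma}\label{fs}
For $H,H'\in\Bc_k$ and $d=d_{1,k}(H,H')$,
$$d_1(\FS_k(H),\FS_k(H'))\leq d+\frac{\Kc_k(H)+\Kc_k(H')}{2k}+\frac{C_1}k\big(1+d+d_{1,k}(H',O_k)\big).$$
\end{lemma}

\begin{proof}
Diagonalize $H$ and $H'$ simultaneously, and let $H''$ be the diagonal form whose entries are the maxima of theirs. Then
$$d=\AM_k(H)+\AM_k(H')-2\AM_k(H''),\qquad d_{1,k}(H'',H')\leq d.$$
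Also $\FS_k(H'')\leq\min(\FS_k(H),\FS_k(H'))$. By \eqref{d1}, the left side of the asserted inequality is at most
$$\AM(\FS_k(H))+\AM(\FS_k(H'))-2\AM(\FS_k(H''))=d+\frac{\Kc_k(H)+\Kc_k(H')-2\Kc_k(H'')}{2k}.$$
It remains to apply \eqref{lower} to $H''$.
\end{proof}

We call $U_k\in\Bc_k$ a \emph{recovery sequence} for $u\in\Ec^2$ if
$$U_k\to u,\qquad\Kc_k(U_k)\to\Kc(u),\qquad U_k\leq e^{k^{3/2}}O_k\ \text{ for large }k.$$
The last condition will be needed for the iteration.

\begin{theorem}\label{gamma}
Let $u\in\Ec^2$ and $\tau>0$.
\begin{itemize}
\item[(i)] The potential $u$ has a recovery sequence.
\item[(ii)] If $H_k\to u$, then $\liminf_k\Kc_k(H_k)\geq\Kc(u)$.
\item[(iii)] If $H_k\to u$, then $R_{k,\tau}(H_k)\to R_\tau(u)$. If $u\in\Hc$, then also $\Kc_k^\tau(\Hilb_k(u))\to\Kc^\tau(u)$.
\item[(iv)] If $H_k\to u$ and $\sup_k\Kc_k(H_k)<\infty$, then $d_1(\FS_k(H_k),u)\to0$.
\end{itemize}
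\end{theorem}

\begin{proof}
(i) Take $v_j$ as in Theorem \ref{bdl}(i). By Lemma \ref{asym}(i) and \eqref{dist}, for each $j$ the following hold for all large $k$:
\begin{gather*}
|\Kc_k(\Hilb_k(v_j))-\Kc(v_j)|\leq1/j,\qquad\Hilb_k(v_j)\leq e^{k^{3/2}}O_k,\\
d_{2,k}(\Hilb_k(v_j),\Hilb_k(v_i))\leq d_2(v_j,v_i)+1/j\quad\text{for all }i\leq j.
\end{gather*}
So $U_k=\Hilb_k(v_{j(k)})$ is a recovery sequence if $j(k)\to\infty$ slowly enough.

Next we prove that
\begin{equation}\label{moreau}
\liminf_k\Kc_k^\tau(\Hilb_k(w))\geq\Kc^\tau(w)\qquad(w\in\Hc).
\end{equation}
Fix $v\in\Hc$ and let $G_k,A_k$ be as in Lemma \ref{asym}. Let $H\in\Bc_k$ be arbitrary and put $B=\log_{\Hilb_k(v)}H$. Convexity and \eqref{emi} give
\begin{align*}
\Kc_k(H)+\frac{d_{2,k}(H,\Hilb_k(w))^2}{2\tau}&\geq\Kc_k(\Hilb_k(v))+\langle G_k,B\rangle+\frac{\|B-A_k\|_2^2}{2\tau}\\
&\geq\Kc_k(\Hilb_k(v))+\langle G_k,A_k\rangle-\frac\tau2\|G_k\|_2^2.
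\end{align*}
The last line does not depend on $H$. By Lemma \ref{asym}, its lower limit is at least $\mathcal D_\tau(v,w)$. Taking the supremum over $v$ and using Theorem \ref{dual}, we obtain \eqref{moreau}.

(ii) For $w\in\Hc$, \eqref{moreau} gives $\liminf_k\Kc_k(H_k)\geq\Kc^\tau(w)-d_2(u,w)^2/2\tau$. Let $w\to u$ and then $\tau\to0$.

(iii) Let $w\in\Hc$ and let $U_k$ be a recovery sequence for $R_\tau(w)$. Then
$$\Kc_k(U_k)+\frac{d_{2,k}(U_k,\Hilb_k(w))^2}{2\tau}\to\Kc^\tau(w).$$
Together with \eqref{moreau}, this shows that $\Kc_k^\tau(\Hilb_k(w))\to\Kc^\tau(w)$. By \eqref{strong} it also shows that $d_{2,k}(U_k,R_{k,\tau}(\Hilb_k(w)))\to0$. So $R_{k,\tau}(\Hilb_k(w))\to R_\tau(w)$. All resolvents are $1$-Lipschitz, so the general case follows on letting $w\to u$.

(iv) Lemma \ref{fs} with $H'=\Hilb_k(v)$ gives $\limsup_kd_1(\FS_k(H_k),v)\leq d_2(u,v)$ for all $v\in\Hc$. Let $v\to u$.
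\end{proof}

\section{A variational inequality for Donaldson's iteration}\label{seciter}

Let $e^{\delta_1},\dots,e^{\delta_N}$ be the eigenvalues of $\mu(H)$. Since $\tr\mu(H)=N$,
$$D(H):=-\frac1N\log\det\mu(H)=\frac1N\sum_i(e^{\delta_i}-1-\delta_i)\geq0.$$
The first inequality below is Donaldson's \cite{Do2}.

\begin{lemma}\label{descent}
For $H\in\Bc_k$ and $0<a\leq k$,
$$2D(H)\leq\Kc_k(H)-\Kc_k(T_kH),\qquad d_{1,k}(H,T_kH)\leq\frac a{k^2}+\frac3aD(H).$$
\end{lemma}

\begin{proof}
Let $u=\FS_k(H)$. By concavity of $\AM$ and Jensen's inequality,
$$k\big(\AM(\FS_k(T_kH))-\AM(u)\big)\leq\int_X\log B_k(u)\,\MA(u)\leq0.$$
Also $k(\AM_k(T_kH)-\AM_k(H))=D(H)$. This gives the first inequality.

If $0<\varepsilon\leq1$ and $|\delta|\geq\varepsilon$, then $e^\delta-1-\delta\geq\varepsilon|\delta|/3$, by convexity. Hence $|\delta|\leq\varepsilon+3(e^\delta-1-\delta)/\varepsilon$ for all real $\delta$. Apply this with $\varepsilon=a/k$ to $d_{1,k}(H,T_kH)=(kN)^{-1}\sum_i|\delta_i|$.
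\end{proof}

\begin{proposition}\label{step}
Let $H,U\in\Bc_k$ and $\Lambda>0$. If $H\geq e^{1-\Lambda}U$ and $T_kH\geq e^{1-\Lambda}U$, then
$$d_{2,k}(T_kH,U)^2-d_{2,k}(H,U)^2\leq\frac{\Kc_k(U)-\Kc_k(H)}{k^2}+\frac{\Lambda}{k^2}\big(\Kc_k(H)-\Kc_k(T_kH)\big).$$
\end{proposition}

\begin{proof}
Write $H=U(M\cdot,\cdot)$ and $T_kH=U(M'\cdot,\cdot)$, with $M,M'$ positive and $U$-selfadjoint. Then $M^{-1}M'=\mu:=\mu(H)$ and $\log_HU=k^{-1}\log M$. The function
$$\phi(y)=\tfrac12(\log y)^2+\Lambda\log y$$
has $\phi''(y)=(1-\Lambda-\log y)/y^2$. So it is concave on $[e^{1-\Lambda},\infty)$, which contains the spectra of $M$ and $M'$. The trace of a concave function of a Hermitian matrix is concave. Hence
$$\tr\phi(M')-\tr\phi(M)\leq\tr\big(\phi'(M)(M'-M)\big)=\tr\big((\log M+\Lambda)(\mu-1)\big).$$
By \eqref{grad} and the convexity of $\Kc_k$, the right side equals
$$\frac N2\big\langle\log_HU,\nabla\Kc_k(H)\big\rangle\leq\frac N2\big(\Kc_k(U)-\Kc_k(H)\big).$$
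The left side equals
$$\frac{Nk^2}2\big(d_{2,k}(T_kH,U)^2-d_{2,k}(H,U)^2\big)-N\Lambda D(H).$$
Now divide by $Nk^2/2$ and apply the first inequality of Lemma \ref{descent}.
\end{proof}

Only a lower bound on $H$ is required in this proposition. Such a bound follows from the control of $\sup_X\FS_k(H)$, as we now show.

\begin{proposition}\label{evi}
Suppose that $d_{2,k}(H_k,O_k)$ and $\Kc_k(H_k)$ are bounded above. Let $x_k(t)$ be either $T_k^{\lfloor2k^2t\rfloor}H_k$, or the solution of \eqref{bal} starting at $H_k$. Fix $t_*<\infty$. Then, for large $k$:
\begin{itemize}
\item[(i)] The function $t\mapsto\Kc_k(x_k(t))$ is nonincreasing. Both $|\Kc_k(x_k(t))|$ and $d_{2,k}(x_k(t),O_k)$ are bounded on $[0,t_*]$, uniformly in $k$.
\item[(ii)] Suppose that $U_k\leq e^{k^{3/2}}O_k$ and that $\Kc_k(U_k)$ is bounded. Then, uniformly for $0\leq s\leq t\leq t_*$,
$$\tfrac12d_{2,k}(x_k(t),U_k)^2-\tfrac12d_{2,k}(x_k(s),U_k)^2\leq(t-s)\big(\Kc_k(U_k)-\Kc_k(x_k(t))\big)+o(1).$$
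\end{itemize}
\end{proposition}

\begin{proof}
Monotonicity is clear for the flow, and follows from Lemma \ref{descent} for the iteration. Put $e_k(t)=\Kc_k(H_k)-\Kc_k(x_k(t))$ and $a=3C_1$. In both cases, for $k\geq a$,
$$d_{1,k}(H_k,x_k(t))\leq2at+\frac3{2a}e_k(t).$$
For the iteration this is the sum of the inequalities in Lemma \ref{descent}. For the flow it follows from $d_{2,k}(H_k,x_k(t))^2\leq t\,e_k(t)$. Inserting it in \eqref{lower} gives $e_k(t)\leq C+e_k(t)/2$ on $[0,t_*]$. Here and below $C$ is independent of $k$ and $t$. Hence $|\Kc_k(x_k(t))|$ and $d_{1,k}(x_k(t),O_k)$ are bounded.

For the flow, convexity gives
$$\frac12\frac d{dt}d_{2,k}(x_k(t),U_k)^2\leq\Kc_k(U_k)-\Kc_k(x_k(t)).$$
Integrating and using monotonicity proves (ii) with no error term.

For the iteration, Lemma \ref{fs} with $H'=O_k$ shows that $\FS_k(x_k(t))$ is $d_1$-bounded. So $\FS_k(x_k(t))\leq C$ by \eqref{C0}. A section of unit norm for $x_k(t)$ therefore has pointwise squared norm at most $Ne^{Ck}$. Integrating over $X$, we get
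$$x_k(t)\geq N^{-1}e^{-Ck}O_k\geq N^{-1}e^{-Ck-k^{3/2}}U_k.$$
Thus Proposition \ref{step} applies with $\Lambda=O(k^{3/2})$ to every step up to time $t_*$. Sum it over the steps between the times $s$ and $t$. The terms containing $\Lambda$ telescope, and contribute at most $\Lambda e_k(t_*)/k^2=O(k^{-1/2})$. The number of steps is $2k^2(t-s)+O(1)$, and $\Kc_k\geq\Kc_k(x_k(t))$ at each of them. This proves (ii).

Finally, (ii) with $U_k=O_k$ and $s=0$ bounds $d_{2,k}(x_k(t),O_k)$.
\end{proof}

\section{The large $k$ limit}\label{secmain}

\subsection{Convergence to the weak Calabi flow}

The next theorem contains Theorem \ref{A}. Indeed, for $c_0\in\Hc$ one may take $H_k=\Hilb_k(c_0)$, by \eqref{dist} and Lemma \ref{asym}. By Theorem \ref{gamma}(i), it also applies to every $c_0\in\Ec^2$ of finite K-energy.

\begin{theorem}\label{main}
Suppose that $H_k\to c_0\in\Ec^2$ and $\sup_k\Kc_k(H_k)<\infty$. Let $c_t$ be the weak Calabi flow starting at $c_0$. Let $x_k(t)$ be either $T_k^{\lfloor2k^2t\rfloor}H_k$, or the solution of \eqref{bal} starting at $H_k$. Then:
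\begin{itemize}
\item[(i)] $x_k(t_k)\to c_t$ whenever $t_k\to t\in[0,\infty)$;
\item[(ii)] $d_1(\FS_k(x_k(t)),c_t)\to0$ locally uniformly in $t\in[0,\infty)$;
\item[(iii)] $\Kc_k(x_k(t))\to\Kc(c_t)$ for every $t>0$;
\item[(iv)] for the balancing flow, $2k\|\mu(x_k(t))-1\|_2\to|\partial\Kc|(c_t)$ for almost every $t>0$.
\end{itemize}
\end{theorem}

\begin{proof}
By Theorem \ref{gamma}(ii), $\Kc(c_0)<\infty$. In this proof we write $d=d_{2,k}$.

(i) Suppose first that $t=0$. Proposition \ref{evi} with $U_k=\Hilb_k(v)$ gives
$$\limsup_kd(x_k(t_k),\Hilb_k(v))\leq d_2(c_0,v)\qquad\text{for all }v\in\Hc.$$
Letting $v\to c_0$ proves the assertion.

Now let $t>0$, and let $C$ bound $|\Kc_k(x_k(\cdot))|$ on $[0,t+1]$. Fix an integer $m\geq1$ and put
$$\tau=t/m,\qquad w_j=R_\tau^j(c_0),\qquad y_k^j=x_k(jt_k/m)\qquad(0\leq j\leq m).$$
Let $U_k^0=H_k$, and for $j\geq1$ let $U_k^j$ be a recovery sequence for $w_j$. Note that $\Kc(w_j)<\infty$.

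Fix $j<m$ and put $W_k=R_{k,\tau}(U_k^j)$. Since $\Kc_k^\tau(U^j_k)\geq\Kc_k(W_k)$, inequality \eqref{strong} gives
$$\tfrac12d(y_k^j,W_k)^2-\tfrac12d(y_k^j,U_k^j)^2\leq\tau\big(\Kc_k(y_k^j)-\Kc_k(W_k)\big).$$
By Theorem \ref{gamma} we have $W_k\to w_{j+1}$. Hence $d(W_k,U_k^{j+1})\to0$ and $\liminf_k\Kc_k(W_k)\geq\Kc(w_{j+1})$. All the distances involved are bounded, so
$$\tfrac12d(y_k^j,U_k^{j+1})^2-\tfrac12d(y_k^j,U_k^j)^2\leq\tau\big(\Kc_k(y_k^j)-\Kc(w_{j+1})\big)+o(1).$$
On the other hand, Proposition \ref{evi} gives
$$\tfrac12d(y_k^{j+1},U_k^{j+1})^2-\tfrac12d(y_k^j,U_k^{j+1})^2\leq\tau\big(\Kc(w_{j+1})-\Kc_k(y_k^{j+1})\big)+o(1).$$
Add the last two inequalities and sum over $j$. Both sides telescope, and $y_k^0=U_k^0$. Therefore
$$\tfrac12d(x_k(t_k),U_k^m)^2\leq\tau\big(\Kc_k(y_k^0)-\Kc_k(y_k^m)\big)+o(1)\leq\frac{2Ct}m+o(1).$$
Since $U_k^m\to w_m$, it follows that for every $v\in\Hc$
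$$\limsup_k\big|d(x_k(t_k),\Hilb_k(v))-d_2(c_t,v)\big|\leq2\sqrt{Ct/m}+d_2\big(R_{t/m}^m(c_0),c_t\big).$$
The right side tends to $0$ as $m\to\infty$. This proves (i).

(ii) By (i) and Theorem \ref{gamma}(iv), $d_1(\FS_k(x_k(t_k)),c_t)\to0$ whenever $t_k\to t$. As $t\mapsto c_t$ is continuous, this is locally uniform convergence.

(iii) Theorem \ref{gamma}(ii) gives $\liminf_k\Kc_k(x_k(t))\geq\Kc(c_t)$. For $0<s<t$, apply Proposition \ref{evi} with a recovery sequence $U_k$ for $c_s$. By (i), $d(x_k(s),U_k)\to0$, so $\limsup_k\Kc_k(x_k(t))\leq\Kc(c_s)$. Now let $s\uparrow t$.

(iv) Along the gradient flow of a smooth convex function, the function is convex in time. By (iii), the derivatives $-\|\nabla\Kc_k(x_k(t))\|_2^2$ therefore converge to the derivative of $\Kc(c_t)$ wherever the latter exists. We conclude by \eqref{grad}.
\end{proof}

\subsection{Convergence of the optimal destabilizers}

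Let $\lambda$ be the supremum of $-\lim_{s\to\infty}\Kc(\gamma_s)/s$ over unit speed geodesic rays in $\Ec^2$ starting at $0$. We assume $\lambda>0$. Xia \cite[Theorem 1.1, Corollary 1.2]{Xi} proved that
\begin{equation}\label{xia}
\lambda=\inf_{\Ec^2}|\partial\Kc|,
\end{equation}
and that the supremum is attained by a unique ray $\gamma$.

Define $\lambda_k$ in the same way, using $\Kc_k$ and unit speed rays in $\Bc_k$ starting at $O_k$. The slope is lsc on the unit sphere of the tangent space, so there is a maximizing ray $\gamma^k$. When $\lambda_k>0$, it is the ray determined by Kempf's optimal one-parameter subgroup.

Hisamoto's theorem \cite{Hi} states that, when the left side is positive,
\begin{equation}\label{his}
\inf_{v\in\Hc}\Big(\int_X(S_v-\bar S)^2\MA(v)\Big)^{1/2}=\sup_{(\mathcal X,\mathcal L)}\frac{-M^{\rm NA}(\mathcal X,\mathcal L)}{\|(\mathcal X,\mathcal L)\|_2}.
\end{equation}
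The supremum is over normal ample test configurations of nonzero $L^2$ norm, and $M^{\rm NA}$ is the non-Archimedean K-energy of \cite{BHJ}.

\begin{theorem}\label{kempf}
Assume $\lambda>0$. Let $k\to\infty$ along a sequence such that every positive integer divides all but finitely many of its terms. Then $\lambda_k\to\lambda$. Moreover, for every $s\geq0$ we have $\gamma^k_s\to\gamma_s$ and $d_1(\FS_k(\gamma_s^k),\gamma_s)\to0$.
\end{theorem}

\begin{proof}
The ratio in \eqref{his} is unchanged by normalized base change. So we may restrict to test configurations with reduced central fibre, for which $M^{\rm NA}$ is the Donaldson--Futaki invariant \cite{BHJ}. For sufficiently divisible $k$, the centred weights of such a configuration define a geodesic ray in $\Bc_k$ starting at $O_k$. As $k\to\infty$, its speed tends to $\|(\mathcal X,\mathcal L)\|_2$, and the slope of $\Kc_k$ along it tends to the Donaldson--Futaki invariant \cite{Do3,BHJ}. By \eqref{slope} and \eqref{xia}, the left side of \eqref{his} is at least $\lambda$. Hence $\liminf_k\lambda_k\geq\lambda$.

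By convexity,
\begin{equation}\label{rays}
\Kc(\gamma_s)\leq-\lambda s,\qquad\Kc_k(\gamma^k_s)\leq\Kc_k(O_k)-\lambda_ks,
\end{equation}
and $\Kc_k(O_k)\to0$. Define $\varepsilon(\tau)$ by $\Kc^\tau(0)=-\tau\lambda^2/2-\tau\varepsilon(\tau)$. Testing with $\gamma_{\tau\lambda}$ shows that $\varepsilon(\tau)\geq0$. For any $u$ of finite slope, the definition of $|\partial\Kc|$ gives
$$\Kc^\tau(0)\geq\Kc(u)-|\partial\Kc|(u)\,d_2(u,0)-\frac\tau2|\partial\Kc|(u)^2.$$
So $\varepsilon(\tau)\to0$ as $\tau\to\infty$, by \eqref{xia}.

Testing with $\gamma^k_{\tau\lambda_k}$ gives $\Kc_k^\tau(O_k)\leq\Kc_k(O_k)-\tau\lambda_k^2/2$. By Theorem \ref{gamma}(iii), $\limsup_k\lambda_k^2\leq\lambda^2+2\varepsilon(\tau)$ for every $\tau$. Hence $\lambda_k\to\lambda$.

Fix $s$, and take $\tau$ so large that $r=\tau\lambda>s$. By \eqref{strong}, \eqref{rays} and Theorem \ref{gamma}(iii),
$$d_2(\gamma_r,R_\tau(0))^2\leq2\tau^2\varepsilon(\tau),\qquad\limsup_kd_{2,k}(\gamma_r^k,R_{k,\tau}(O_k))^2\leq2\tau^2\varepsilon(\tau).$$
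Choose $U_k\to\gamma_r$ and $W_k\to\gamma_s$. Since $R_{k,\tau}(O_k)\to R_\tau(0)$, we get
$$\limsup_kd_{2,k}(\gamma_r^k,U_k)\leq2\tau\sqrt{2\varepsilon(\tau)}.$$
Let $Y_k$ be the point at fraction $\kappa=s/r$ along the geodesic from $O_k$ to $U_k$. The CAT(0) inequality gives
$$\limsup_kd_{2,k}(W_k,Y_k)^2\leq(1-\kappa)s^2+\kappa(r-s)^2-\kappa(1-\kappa)r^2=0.$$
Convexity of the distance gives $d_{2,k}(\gamma_s^k,Y_k)\leq\kappa\,d_{2,k}(\gamma_r^k,U_k)$. Therefore
$$\limsup_kd_{2,k}(\gamma_s^k,W_k)\leq\frac{2s}\lambda\sqrt{2\varepsilon(\tau)}.$$
Letting $\tau\to\infty$ proves that $\gamma_s^k\to\gamma_s$. The last assertion follows from \eqref{rays} and Theorem \ref{gamma}(iv).
\end{proof}

\end{document}
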